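\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal O}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\W}{\mathcal W}
\newcommand{\G}{\mathcal G}
\newcommand{\U}{\mathcal U}
\newcommand{\Hl}{\mathcal H_{log}}
\newcommand{\Sb}{\mathbb S}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\Fr}{\mathsf{Fr}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\trd}{trd}
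\DeclareMathOperator{\ch}{ch}

\title{Frobenius-constant quantization without admissibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section*{Introduction}

To quantize a symplectic manifold $X$ is to deform its structure sheaf
to a sheaf of $k[[h]]$-algebras whose commutator is, to first order,
the Poisson bracket. In characteristic $p>2$, R.~Bezrukavnikov and
D.~Kaledin \cite{BK} singled out the {\em Frobenius-constant}
quantizations, in which the $p$-th powers of functions remain
central. Such a quantization induces a {\em restricted structure} on
$X$. Their main result \cite[Theorem 1.23]{BK}, for the base $k[[h]]$,
says that the quantizations inducing a given restricted structure
exist and are classified by the \'etale cohomology group
$H^1(X,\Hl)$, where $\Hl=\OO_X^*/\OO_X^{*p}$. It assumes that $X$ is
{\em admissible}: the Frobenius map must be bijective on
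$H^i(X,\OO_X)$ for $i=1,2,3$. This excludes projective manifolds, and
it is suggested in \cite{BK} that manifolds such as K3 surfaces
probably have no Frobenius-constant quantizations.

As recorded in \cite{BV}, the proof only needs the vanishing of
$H^i(X,\OO_X/\OO_X^p)$ for $i=1,2$. The strongest results known to us
that need no vanishing are those of E.~Bogdanova, D.~Kubrak,
R.~Travkin and V.~Vologodsky \cite{BKTV}. For every restricted $X$
they construct a canonical sheaf of {\em categories}, with $h$ ranging
over $\PP^1$, and they classify formal categorical quantizations. They
also show that a Rozansky--Witten class obstructs the passage from the
canonical category to a deformation of $\OO_X$, and that this class is
non-zero on the superspecial K3 surface. This does not decide whether
$\OO_X$ has {\em some} Frobenius-constant quantization.

\medskip

In this paper we determine what becomes of the theorem of \cite{BK}
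when admissibility is dropped. There are three results.

First, both existence and the classification by $H^1(X,\Hl)$ hold for
{\em every} restricted symplectic manifold, if one quantizes a matrix
algebra over $\OO_X$, lets $h$ range over $\PP^1$, and works up to
Morita equivalence (Theorem~\ref{global}). Each class is represented
by an explicit coherent sheaf of algebras. In dimension $2n$ the
matrices have size $p^n$, and this size is optimal.

Second, for surfaces, existence survives in its original form
(Theorem~\ref{surf}). On a restricted K3 or abelian surface, a class
$\gamma\in H^1(X,\Hl)$ comes from a Frobenius-constant quantization if
and only if
$$
\gamma^2=-\chi(\OO_X)\quad\text{in }\F_p.
$$
In particular, the superspecial K3 surface does have such
quantizations, and we classify all of them.

Third, for $p\ge5$, existence in its original form fails in every
dimension $2n\ge4$, and it also fails for some projective manifolds
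(Theorem~\ref{none}). Thus for $p\geq 5$ admissibility can be removed
from the existence theorem for surfaces, and in no higher dimension.

We only treat the quantization base $k[[h]]$, and not the more general
bases of \cite{BK}. For $p=3$ we have no counterexample, and we do not
treat the (quasi-)bielliptic surfaces with trivial canonical class
which occur in that characteristic.

\medskip

Our starting point is the central reduction of differential operators
studied in \cite{BV}; the idea of letting $h$ run over $\PP^1$ comes
from \cite{BKTV}. We rescale this algebra by $\sqrt h$. This is an
algebraic form of the decomposition into Landau levels, familiar from
the theory of magnetic Laplacians (see e.g.\ \cite{GU}). The gerbes of
Morita equivalences and the first obstruction which we use have
counterparts in \cite{BKTV}, and in characteristic $0$ the obstruction
appears in \cite[Remark 4.3]{BK0}; no results of these two papers are
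used. We kill the higher obstructions on surfaces by means of the
reduced norm, and we evaluate the first one by specializing to
$h=\infty$.

Section 1 gives the definitions and the statements. Section 2 contains
the construction and the proof of Theorem~\ref{global}. Surfaces are
treated in Section 3, and the counterexamples in Section 4.

\section{Statements and definitions.}

\subsection{Definitions.}
The field $k$ is algebraically closed of characteristic $p>2$, and a
manifold is a smooth connected variety over $k$. We write
$\Fr:X\to X'$ for the relative Frobenius map, identify the \'etale
sites of $X$ and $X'$, and put $\OO'=\OO_{X'}=\OO_X^p$. Cohomology is
\'etale. The map $d\log$ embeds $\Hl=\OO_X^*/\OO'^*$ into
$\Omega^1_X$, and we write $\bar\gamma\in H^1(X,\Omega_X^1)$ for the
image of $\gamma\in H^1(X,\Hl)$. The symbols $\End$ and $\Hom$, when
applied to sheaves, denote sheaves.

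A {\em restricted manifold} is a manifold $X$ of dimension $2n>0$ with
a section $[\eta]$ of $\Omega^1_X/d\OO_X$ such that $\Omega=d\eta$ is
non-degenerate. By \cite[Theorem 1.12]{BK} (see also
\cite[\S1.3]{BV}), giving $[\eta]$ is the same as giving a restricted
structure $f\mapsto f^{[p]}$ on the Poisson algebra $\OO_X$. For fixed
$\Omega$, the restricted structures form a torsor over
$H^0(X',\Omega^1_{X'})$ if they exist. The local model is
$$
A=k[x_1,y_1,\dots,x_n,y_n]/(x_i^p,y_i^p),\qquad \eta=\sum x_i\,dy_i,
$$
with $\{x_i,y_j\}=\delta_{ij}$ and $x_i^{[p]}=y_i^{[p]}=0$. Its
quantization is the reduced Weyl algebra $D$, generated over $k[h]$ by
$x_i,y_i$, with $[x_i,y_j]=\delta_{ij}h$, $[x_i,x_j]=[y_i,y_j]=0$ and
$x_i^p=y_i^p=0$.

\begin{defn}
A {\em Frobenius-constant quantization} of a restricted manifold $X$
is a sheaf $\OO_h$ of $\OO'[[h]]$-algebras, $h$-adically complete and
without $h$-torsion, with an $\OO'$-algebra isomorphism
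$\OO_h/h\cong\OO_X$ such that
\begin{equation}\label{fc}
[\tilde f,\tilde g]\equiv h\{f,g\}\bmod h^2,\qquad
\tilde f^{\,p}\equiv f^p\cdot1+h^{p-1}f^{[p]}\bmod h^p
\end{equation}
for any lifts $\tilde f,\tilde g$ of functions $f,g$. Isomorphisms are
required to be the identity modulo $h$. The set of isomorphism classes
is denoted by $Q(X)$.
\end{defn}

We take two local facts from \cite[Theorem 1.23 and Sections 3,
4]{BK}; they are reviewed in \cite[\S2]{BV}.
\begin{itemize}
\item[(L1)] Locally on $X'$ there is a faithfully flat $\OO'$-algebra
$R$ and an isomorphism $\OO_X\otimes_{\OO'}R\cong A\otimes R$ of
$R$-algebras which preserves $[\eta]$ and the restricted Poisson
structure.
\item[(L2)] Frobenius-constant quantizations exist on affine $X$, and
any two are \'etale locally isomorphic. Their center is $\OO'[[h]]$,
and their automorphisms are locally inner.
\end{itemize}

\begin{defn}
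A {\em matrix quantization} of rank $r$ consists of a sheaf $\A$ of
$\OO'[[h]]$-algebras, a vector bundle $E$ on $X$ and an isomorphism
$\A/h\cong\End(E)$. We require these data to be Zariski locally of the
form $(\Mat_r(\OO_h),\OO_X^r)$, with $\OO_h$ a Frobenius-constant
quantization.

An {\em equivalence} from $(\A_2,E_2)$ to $(\A_1,E_1)$ is a module $M$
over $\A_1\otimes_{\OO'[[h]]}\A_2^{op}$, locally free of finite rank
over $\OO'[[h]]$, with a bimodule isomorphism
$\iota:M/h\cong\Hom(E_2,E_1)$.
\end{defn}

A Frobenius-constant quantization is regarded as a matrix quantization
with $E=\OO_X$. Equivalences are composed by tensor product.

\begin{lemma}\label{tors}
Equivalences between two matrix quantizations exist \'etale locally,
and are invertible bimodules. The sheaf of their isomorphism classes
is a torsor over $\Hl$, which acts by rescaling $\iota$. The
endomorphisms of the bimodule $M$ are $\OO'[[h]]$, and the
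automorphisms of $(M,\iota)$ are $\U=1+h\OO'[[h]]$.
\end{lemma}

\begin{proof}
By (L2) and the use of matrix units, we may assume that
$\A_1=\A_2=\OO_h$. Lift $\iota^{-1}(1)$ to $m\in M$. Then $M$ is
freely generated by $m$ on either side, so that $ma=\phi(a)m$ for an
automorphism $\phi$ of the quantization. Locally $\phi$ is conjugation
by some $g$, and $g^{-1}m$ identifies $M$ with the bimodule
$\OO_h$. Now $\iota$ is an element of $\OO_X^*$, while the
endomorphisms of $M$ form the center $\OO'[[h]]$.
\end{proof}

Denote the class of this torsor by $\delta(\A_1,\A_2)\in
H^1(X,\Hl)$. Then
$\delta(\A_1,\A_3)=\delta(\A_1,\A_2)+\delta(\A_2,\A_3)$. For two
Frobenius-constant quantizations, the torsor is the sheaf of
isomorphisms modulo conjugation by $1+h\OO_h$. Thus in this case
$\delta$ is, up to sign, the difference of their classes in the sense
of \cite{BK}.

\subsection{Global quantizations.}
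Let $h$ be the coordinate on $\PP^1$.

\begin{defn}
A {\em global quantization} of $X$ is a locally free coherent sheaf of
algebras $\A$ on $X'\times\PP^1$ which is an Azumaya algebra outside
$h=0$, together with the structure of a matrix quantization on its
completion $\wh\A$ along $h=0$. Two global quantizations are {\em
Morita equivalent} if there is a module over $\A_1\otimes\A_2^{op}$,
coherent and locally free on $X'\times\PP^1$, whose restriction to
$h=0$ is isomorphic to $\Hom(E_2,E_1)$.
\end{defn}

Such a bimodule is invertible. Along $h=0$ this is Lemma~\ref{tors}.
Elsewhere it holds because the rank of the bimodule is the product of
the degrees of the two Azumaya algebras.

\begin{theorem}\label{global}
Let $X$ be any restricted manifold of dimension $2n$.
\begin{enumerate}
\item[(i)] $X$ has a canonical global quantization $\A_0$ of rank
$p^n$, functorial for isomorphisms of restricted manifolds.
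\item[(ii)] The map $\rho(\A)=\delta(\wh\A,\wh\A_0)$ is a bijection
from the set of Morita classes of global quantizations onto
$H^1(X,\Hl)$. Every class $\gamma$ has a representative $\A_\gamma$ of
rank $p^n$.
\item[(iii)] For every $n$ and $p$ there is an affine $X$ on which
every global quantization Morita equivalent to $\A_0$ has rank
divisible by $p^n$.
\end{enumerate}
\end{theorem}

The proof is in Subsection~\ref{global.pf}.

\subsection{Quantizations of the structure sheaf.}
The formula $\rho(\OO_h)=\delta(\OO_h,\wh\A_0)$ defines a map
$\rho:Q(X)\to H^1(X,\Hl)$. By \cite{BK}, it is bijective for
admissible $X$. On a proper surface we put
$\gamma^2=\bar\gamma\cup\bar\gamma\in H^2(X,\Omega_X^2)=k$, normalized
so that for line bundles this is the self-intersection number modulo
$p$.

A K3 or abelian surface is {\em superspecial} if the Hodge and the
conjugate filtrations on $H^2_{DR}$ coincide. Equivalently, its
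N\'eron--Severi lattice has rank $b_2$ and discriminant group
$(\Z/p)^2$ (see \cite{O1}, and \cite{MP} for the Tate
conjecture). There is exactly one superspecial K3 surface.

\begin{theorem}\label{surf}
\begin{enumerate}
\item[(i)] For a restricted surface which is not proper, $\rho$ is
surjective.
\item[(ii)] A K3 or abelian surface $X$ admits a restricted structure
if and only if it is superspecial. For any such structure, the image
of $\rho$ is
$$
\{\gamma\in H^1(X,\Hl)\mid \gamma^2=-\chi(\OO_X)\},
$$
and this set is not empty.
\item[(iii)] For the superspecial K3 surface, every non-empty fiber of
$\rho$ is in bijection with the group $H^2(X,\U)\cong hk[[h]]$ of
$k[[h]]$-points of the formal Brauer group of $X'$.
\end{enumerate}
In particular, if $p\ge5$, every restricted surface has a
Frobenius-constant quantization.
\end{theorem}

Part (i) also follows from \cite{BK}, and is included for
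completeness. The last sentence follows from (i) and (ii), since for
$p\ge5$ a proper surface with trivial canonical bundle is K3 or
abelian \cite{BM}. The theorem is proved in Subsection~\ref{surf.pf}.

\begin{theorem}\label{none}
Let $p\ge5$. For every $n\ge2$ there is a quasi-projective symplectic
manifold of dimension $2n$ which admits restricted structures, but has
no Frobenius-constant quantization for any of them. There are also
projective symplectic manifolds with this property.
\end{theorem}

The proof is in Subsection~\ref{none.pf}.

\section{Differential operators.}

\subsection{The Azumaya algebra.}
Put $t=h^{-1}$. For a vector field $\xi$, let
$\kappa(\xi)=\eta(\xi^{[p]})-\xi^{p-1}(\eta(\xi))$. This vanishes when
$\eta$ is exact, so it depends only on $[\eta]$. Let $\D$ be the sheaf
of $\OO'[t]$-algebras generated by $\OO_X$ and by symbols
$\nabla_\xi$, left $\OO_X$-linear in $\xi$, subject to
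\begin{equation}\label{rel}
\begin{gathered}
{}[\nabla_\xi,f]=\xi(f),\qquad
[\nabla_\xi,\nabla_\zeta]=\nabla_{[\xi,\zeta]}-t\,\Omega(\xi,\zeta),\\
\nabla_\xi^p=\nabla_{\xi^{[p]}}+t\,\kappa(\xi).
\end{gathered}
\end{equation}
Choose $\eta$ locally and put $\partial_\xi=\nabla_\xi+t\eta(\xi)$.
The first two relations become those of crystalline differential
operators. By Jacobson's formula, the third becomes
\begin{equation}\label{pcurv}
\partial_\xi^p-\partial_{\xi^{[p]}}=t^p\eta(\xi)^p.
\end{equation}
Crystalline differential operators form an Azumaya algebra of degree
$p^{2n}$ on $T^*X'$ \cite[Theorem 2.2.3]{BMR}, and \eqref{pcurv} says
that $\D$ is locally a pullback of this algebra. So $\D$ is an Azumaya
algebra of degree $p^{2n}$ on $X'\times\mathbb A^1_t$. It is locally
free of rank $p^{2n}$ over $\OO_X[t]$ on either side, and
\begin{equation}\label{infty}
\D/t=\End_{\OO'}(\OO_X).
\end{equation}
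Both sides of \eqref{pcurv} are additive and $p$-linear in $\xi$.
Therefore, after a base change $\OO'\to R$, the relations \eqref{rel}
hold for all $R$-linear derivations of $\OO_X\otimes_{\OO'}R$.

\subsection{Rescaling.}
The algebra generated by a symplectic vector space of dimension $2n$,
with relations $[v,w]=-\Omega(v,w)$ and $v^p=0$, is the matrix algebra
$\End(S)$, where $S=k[Q_1,\dots,Q_n]/(Q_i^p)$. The group $Sp_{2n}$
acts on this algebra. Since the group is simply connected, the action
lifts to $S$. The central element $-1$ acts by a multiple of the
parity operator, so the parity decomposition $S=S_+\oplus S_-$ is
invariant. The tangent bundle of $X$ therefore gives associated vector
bundles $\Sb=\Sb_+\oplus\Sb_-$. Both have trivial determinant.

Let $\eps^2=h$, and let
$$
\W\subset\D\otimes_{k[t]}k[\eps,\eps^{-1}]
$$
be the $k[\eps]$-subalgebra generated by $\OO_X$ and all
$\eps\nabla_\xi$. Its formation commutes with flat base change on
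$X'$. We write $D_R=D\otimes_kR$.

\begin{lemma}\label{landau}
For $R$ as in {\rm (L1)} we have
$\W\otimes_{\OO'}R\cong D_R\otimes_{k[h]}k[\eps]\otimes\End(S)$.
Globally, $\W/\eps\cong\End(\Sb)$.
\end{lemma}

\begin{proof}
Put $P_i=\eps\nabla_{\partial/\partial y_i}$ and
$Q_i=\eps\nabla_{\partial/\partial x_i}$. For $\eta=\sum x_idy_i$, the
function $\kappa$ vanishes on the coordinate vector fields. So
\eqref{rel} gives $P_i^p=Q_i^p=0$, and the only non-zero commutators
between generators are
$$
[P_i,Q_i]=1,\qquad [P_i,y_i]=[Q_i,x_i]=\eps.
$$
It follows that the elements
$$
\hat x_i=x_i+\eps P_i,\qquad \hat y_i=y_i-\eps Q_i
$$
commute with all $P_j,Q_j$ and satisfy the relations of $D$. We obtain
a surjection from $D_R\otimes_{k[h]}k[\eps]\otimes\End(S)$ onto
$\W\otimes R$. After inverting $\eps$, both sides are locally free of
rank $p^{4n}$, so the surjection is injective.

By \eqref{rel}, the subalgebra $\OO_X$ is central in $\W/\eps$, and
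the classes of $\eps\nabla_\xi$ satisfy the relations of $\End(\Sb)$.
Here we use that $\eps^pt=\eps^{p-2}$ and $p>2$. The resulting map
$\End(\Sb)\to\W/\eps$ is an isomorphism by the first claim.
\end{proof}

We now remove the square root. Let $\W=\W_0\oplus\W_1$ be the
decomposition into even and odd parts for $\eps\mapsto-\eps$, and
write $\bar w$ for the class of $w$ in $\End(\Sb)$. Define
\begin{equation}\label{order}
\A=\W_0+\eps^{-1}\{w\in\W_1\mid \bar w(\Sb_-)=0\}\subset\D[t^{-1}].
\end{equation}
In the model of Lemma~\ref{landau}, the $\hat x_i,\hat y_i$ are even
and the $P_i,Q_i$ are odd. Put $L=\End(S_+)\oplus\End(S_-)$. Then
\begin{align*}
\W_0\otimes R&=D_R\otimes
\bigl(L\oplus\eps\Hom(S_+,S_-)\oplus\eps\Hom(S_-,S_+)\bigr),\\
\A\otimes R&=D_R\otimes
\bigl(L\oplus\eps^{-1}\Hom(S_+,S_-)\oplus\eps\Hom(S_-,S_+)\bigr).
\end{align*}
The second algebra is
$D_R\otimes\End(S_+\oplus\eps^{-1}S_-)\cong\Mat_{p^n}(D_R)$. By
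faithfully flat descent, $\A$ is an algebra, locally free of finite
rank over $\OO'[h]$, and $\A[h^{-1}]=\D[t^{-1}]$. Thus $\A$ and $\D$
glue to a sheaf of algebras $\A_0$ on $X'\times\PP^1$.

\begin{prop}\label{canon}
$\A_0$ is a global quantization of rank $p^n$. Its vector bundle $E_0$
is an extension of $\Sb_-$ by $\Sb_+$.
\end{prop}

\begin{proof}
The local formulas show that $h\A\subset\eps\W_1$. They also show that
$\mathcal P=\W_0/h\A$ is, after base change, the block triangular
subalgebra of $\A/h$ which preserves $S_+$, and that reduction modulo
$\eps$ is its projection
$$
\mathcal P\to\End(\Sb_+)\times\End(\Sb_-)
$$
onto the diagonal blocks. This projection identifies the center of
$\A/h$ with $\OO_X$, sending $\hat x_i,\hat y_i$ to $x_i,y_i$. Put
$$
E_0=(\A/h)\otimes_{\mathcal P}\Sb_+.
$$
After base change this is the standard module of a matrix algebra.
Hence $E_0$ is a vector bundle with $\A/h=\End(E_0)$. It contains
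$\Sb_+$, with quotient
$\Hom(\Sb_+,\Sb_-)\otimes_{\End(\Sb_+)}\Sb_+=\Sb_-$.

Trivialize $E_0$ on an affine open set and lift the matrix units. This
gives $\wh\A=\Mat_{p^n}(\OO_h)$, with $\OO_h=e\wh\A e$ for a rank one
idempotent $e$. Take $R$ as in (L1) and localize it at any prime.
Then $D\otimes_{k[h]}R[[h]]$ is a local ring, so $e$ becomes conjugate
to the standard idempotent. Therefore
\begin{equation}\label{model}
\OO_h\otimes_{\OO'[[h]]}R[[h]]\cong D\otimes_{k[h]}R[[h]],
\end{equation}
and modulo $h$ this is the isomorphism of (L1). The congruences
\eqref{fc} hold in the reduced Weyl algebra. By faithful flatness they
hold in $\OO_h$.
\end{proof}

\subsection{Classification.}\label{global.pf}

\begin{proof}[Proof of Theorem~\ref{global}]
Part (i) is Proposition~\ref{canon}.

To construct $\A_\gamma$, let $f\in\OO_X^*$ act on $\D$ by
$a\mapsto f^{-1}af$. This action factors through $\Hl$. It sends
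$\eps\nabla_\xi$ to $\eps\nabla_\xi+\eps\,\xi(f)/f$, so it preserves
$\W$ and is trivial on $\W/\eps$. Hence $\Hl$ acts on the pair
$(\A_0,E_0)$, and on $E_0$ it acts by
$$
a\otimes s\mapsto f^{-1}af\otimes s=f^{-1}a\otimes fs.
$$
Thus $f$ acts as the inner automorphism of the pair given by
$f^{-1}\in\A$, followed by multiplication of $E_0$ by the scalar
$f$. The corresponding self-equivalence is the trivial one with
$\iota$ rescaled by $f$. Let $(\A_\gamma,E_\gamma)$ be the twist of
$(\A_0,E_0)$ by an $\Hl$-torsor of class $\gamma$. By what we have
just seen, this torsor maps isomorphically to the torsor of
Lemma~\ref{tors}. So $\rho(\A_\gamma)=\gamma$.

Morita equivalent quantizations have the same $\rho$. Conversely, let
$\A_1,\A_2$ be global quantizations of ranks $r_1,r_2$ with
$\delta(\wh\A_1,\wh\A_2)=0$. Consider the \'etale stack $\G$ on
$X'\times\PP^1$ of locally free bimodules of rank $r_1r_2p^{2n}$ whose
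restriction to $h=0$ is locally isomorphic to $\Hom(E_2,E_1)$.

We claim that $\G$ is a $\mathbb G_m$-gerbe. Outside $h=0$ this is
standard. At a closed point of $X'\times\{0\}$, a bimodule structure
on a free module with prescribed reduction modulo $h$ is a solution of
finitely many polynomial equations. Lemma~\ref{tors} gives a solution
over the complete local ring, and Artin approximation \cite{A1} gives
one in an \'etale neighborhood. For two objects of $\G$, the sheaf of
bimodule maps between them is coherent. By Lemma~\ref{tors}, its
completion is free of rank one and is generated by an isomorphism. The
same is then true near the point, which proves the claim.

Completion turns $\G$ into a gerbe on $X'$ bound by $\OO'[[h]]^*$.
Since $\delta=0$, the torsor of Lemma~\ref{tors} has a section. The
equivalences belonging to this section reduce the completed gerbe to
one bound by $\U$. So $\G$ is trivial on $X'\times\{0\}$. But
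$H^2(X'\times\PP^1,\mathbb G_m)$ embeds into
$\Br(\PP^1_{k(X')})=\Br(k(X'))$, and hence $\G$ has a global object
$M$. We have $M/h\cong\Hom(E_2,E_1)\otimes N$ for a line bundle $N$ on
$X$, and the image of $N$ in $H^1(X,\Hl)$ is $\pm\delta=0$. Thus
$N=\Fr^*N'$ for a line bundle $N'$ on $X'$, and $M\otimes N'^{-1}$ is
a Morita equivalence. This proves (ii).

For (iii), take $X=\mathbb G_m^{2n}$ with coordinates $z_i$, and
$$
\eta=\sum_{i=1}^{2n}c_i\frac{dz_i}{z_i}+\sum_{j=1}^nz_j\,dz_{n+j},
$$
where the $c_i\in k$ are linearly independent over $\F_p$. Let
$u_i=\partial_\xi$ for $\xi=z_i\,\partial/\partial z_i$. The algebra
$\D\otimes_{k[t]}k(t)$ has the $k(t)$-basis $z^au^b$, with
$a\in\Z^{2n}$ and $0\le b_i<p$. Filter it by the lowest total degree
in $z$. By \eqref{pcurv}, the associated graded ring is a ring of skew
Laurent polynomials in the $z_i$ over
$$
k(t)[u_1,\dots,u_{2n}]/(u_i^p-u_i-c_i^pt^p).
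$$
This coefficient ring is a field by Artin--Schreier theory, since for
$c\ne0$ the element $c^pt^p$ is not of the form $g^p-g$ with
$g\in k(t)$. So $\D\otimes k(t)$ has no zero divisors, and the generic
fiber of $\A_0$ is a division algebra of degree $p^{2n}$. A Morita
equivalent quantization of rank $r$ has degree $rp^n$, so $p^n$
divides $r$.
\end{proof}

\section{Obstructions.}

\subsection{The first obstruction.}
In this section $X$ is quasi-projective, so that \'etale cohomology
may be computed by \v Cech cocycles \cite{A2}.

Let $(\A,E)$ be a matrix quantization. A {\em lift} of $E$ is an
$\A$-module $M$, locally free of finite rank over $\OO'[[h]]$, with an
isomorphism $M/h\cong E$. Then $\End_\A(M)^{op}$ is a
Frobenius-constant quantization, and $M$ is an equivalence from it to
$\A$. On an affine open set, a lift exists, is projective, and is
unique up to isomorphism. Choose lifts $M_a$ on an affine cover
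$\{U_a\}$, and isomorphisms of lifts $m_{ab}:M_b\to M_a$. Then
$$
m_{ab}m_{bc}m_{ac}^{-1}\equiv1+h\,o_{abc}\bmod h^2,
$$
and the cocycle $o_{abc}$ defines a class $o(\A)\in H^2(X,\OO_X)$. It
vanishes for Frobenius-constant quantizations. Let $\Theta$ denote the
Poisson bivector.

\begin{lemma}\label{quad}
There is a class $\theta=\theta(\A)\in H^1(X,T_X)$ such that for every
matrix quantization $\A_1$, with $\delta=\delta(\A_1,\A)$,
$$
o(\A_1)\equiv o(\A)+\langle\theta,\bar\delta\rangle
-\tfrac12\Theta(\bar\delta,\bar\delta)
$$
modulo the image of $H^2(X,\OO')$. The class $\theta$ is additive for
exterior products of Frobenius-constant quantizations.
\end{lemma}

\begin{proof}
The elements $1+hf$ are central modulo $h^2$. So the $m_{ab}$ glue the
algebras $\End_\A(M_a)/h^2$ to a sheaf of algebras $\OO_1$. With the
product $\frac12(uv+vu)$, this is a commutative first order
deformation of $\OO_X$. Since $X$ is smooth, there are local sections
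$\sigma_a:\OO_X\to\OO_1$ with
$$
\sigma_a(f)\sigma_a(g)=\sigma_a(fg)-\tfrac h2\{f,g\},\qquad
\sigma_b=\sigma_a+h\theta_{ab}.
$$
Here $\theta_{ab}$ is the Kodaira--Spencer cocycle, whose class is
additive for exterior products. The $\sigma_a$ are $\OO'$-linear by
\eqref{fc}, because $p-1\ge2$.

After an \'etale refinement of the cover, choose equivalences $N_a$
from $\A$ to $\A_1$ and bimodule isomorphisms $n_{ab}:N_b\to N_a$.
Modulo $h$, the map $n_{ab}$ is multiplication by a unit
$u_{ab}^{-1}$, and $\alpha_{ab}=d\log u_{ab}$ represents
$\pm\bar\delta$, with a universal sign. Moreover,
$z_{abc}=n_{ab}n_{bc}n_{ac}^{-1}$ lies in $\OO'[[h]]^*$.

Put $g_{ab}=\sigma_a(u_{ab})$. The modules $N_a\otimes_\A M_a$ are
lifts of $E_1$, and the maps $n_{ab}\otimes g_{ab}m_{ab}$ are
isomorphisms of lifts modulo $h^2$. Their coboundary is
$z_{abc}\,g_{ab}g_{bc}g_{ac}^{-1}(1+h\,o_{abc})$. Finally,
$$
g_{ab}g_{bc}=\sigma_a(u_{ab}u_{bc})
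\bigl(1+h\langle\theta_{ab},\alpha_{bc}\rangle
-\tfrac h2\Theta(\alpha_{ab},\alpha_{bc})\bigr),
$$
and $z_{abc}\,\sigma_a(u_{ab}u_{bc})g_{ac}^{-1}$ lies in $1+h\OO'$.
This gives the formula, with $\theta=\pm[\theta_{ab}]$.
\end{proof}

\subsection{Reduced norms.}
Let $X$ be a surface. By \eqref{model} and (L2), the algebra
$\OO_h[h^{-1}]$ is Azumaya of degree $p$ for any Frobenius-constant
quantization $\OO_h$. Let $\trd$ and $\Nrd$ be its reduced trace and
norm.

\begin{lemma}\label{norm}
We have $\trd(\OO_h)\subset h^{p-1}\OO'[[h]]$, and $h^{1-p}\trd$
induces an $\OO'$-linear surjection $\tau:\OO_X\to\OO'$ with
$\tau(1)=0$, independent of $\OO_h$. If $a\in\OO_h$ lifts $f$, then
modulo $h^{j+p}$,
$$
\Nrd(1+h^ja)\equiv
\begin{cases}
1+h^p(\tau(f)+f^p),&j=1,\\
1+h^{j+p-1}\tau(f),&j\ge2.
\end{cases}
$$
\end{lemma}

\begin{proof}
The algebra $D$ acts on $k[h][y]/y^p$, with
$x=h\,\partial/\partial y$. For $0\le i,l<p$, the trace of $y^ix^l$
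vanishes unless $i=l=p-1$, in which case it is $-h^{p-1}$. Together
with \eqref{model} and (L2), this proves the first claim.

Write $\Nrd(1+h^ja)=\sum_{i=0}^ph^{ij}e_i(a)$. By Newton's identities,
$e_i(a)$ is divisible by $h^{p-1}$ for $0<i<p$. By the
Cayley--Hamilton theorem, $e_p(a)\equiv f^p\bmod h$. The formula
follows, since $jp\ge j+p$ for $j\ge2$.
\end{proof}

From now on, until the proof of Theorem~\ref{surf}, let $X$ be a
restricted K3 or abelian surface. The map
$\tau:H^2(X,\OO_X)\to H^2(X,\OO')$ is a surjection of one-dimensional
spaces, hence a bijection. Since $\tau(\OO')=0$,
\begin{equation}\label{zero}
\text{the natural map }H^2(X,\OO')\to H^2(X,\OO_X)\text{ is zero.}
\end{equation}
The map $f\mapsto f^p$ induces a $p$-linear bijection
$H^2(X,\OO_X)\to H^2(X,\OO')$. So the solutions of $\tau(o)+o^p=0$
form an $\F_p$-line $\Lambda\subset H^2(X,\OO_X)$.

\begin{prop}\label{higher}
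Let $(\A,E)$ be a global quantization of $X$. Then
$o(\A)\in\Lambda$. If $o(\A)=0$, then $E$ has a lift. More generally,
if $o(\A)=0$ and $\beta$ is a $2$-cocycle with values in $\U$ such
that $\beta^p$ is a coboundary, then the $m_{ab}$ can be chosen with
$m_{ab}m_{bc}m_{ac}^{-1}=\beta_{abc}$.
\end{prop}

\begin{proof}
The sheaf $\U$ has a complete filtration with coherent quotients, so
we may work with a finite affine Zariski cover.

We first show that the Brauer class of $\A$ on
$X'\times\mathbb A^1_t$ is killed by $p$. By Theorem~\ref{global} we
may assume for this that $\A=\A_\gamma$. This algebra has degree $p^2$
and is locally free of rank $p^2$ over its subalgebra $\OO_X[t]$, so
it splits on $X\times\mathbb A^1_t$. The absolute Frobenius map of
$X'\times\mathbb A^1_t$ factors through this scheme, and it acts on
the Brauer group by multiplication by $p$.

Thus there is a twisted splitting module $W$ for $\A$ on
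$X'\times\mathbb A^1_t$, and a line bundle $N$ twisted by the $p$-th
power of the same gerbe. For a lift $M$ over an affine open set $U$,
the twisted bundle $\Hom_\A(W,M[h^{-1}])$ has rank $p$, and
$$
\lambda(M)=\det\Hom_\A(W,M[h^{-1}])\otimes N
$$
is an ordinary invertible module over $\OO'(U)((h))$. An automorphism
of $M$ acts on $\lambda(M)$ by its reduced norm. The ring
$\OO'(U)[[h]]$ is regular and complete, so $\lambda(M)$ comes from a
line bundle on $U'$. Refining the cover, we may therefore trivialize
all $\lambda(M_a)$.

Suppose that for some $j\ge1$ we have
$$
m_{ab}m_{bc}m_{ac}^{-1}=\beta_{abc}(1+h^ja_{abc}).
$$
This always holds for $j=1$. The reductions of the $a_{abc}$ modulo
$h$ form a cocycle, with class $o_j\in H^2(X,\OO_X)$. By \eqref{zero}
we have $o_1=o(\A)$. If $o_j=0$, we can pass from $j$ to $j+1$ by
changing the $m_{ab}$ in order $h^j$.

Applying $\lambda$, we see that
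$\beta_{abc}^p\Nrd(1+h^ja_{abc})$ is the coboundary of the units
$\lambda(m_{ab})$. The group of units of $\OO'(U)((h))$ is
$h^\Z\times\OO'(U)^*\times\U(U)$. Projecting to the last factor, we
find that $\Nrd(1+h^ja_{abc})$ is the coboundary of a cochain
$\mu_{ab}$ with values in $\U$. By Lemma~\ref{norm}, this cochain
defines a line bundle on $X'\otimes k[h]/h^{j+p-1}$. The obstruction
to extending it one step further is $\tau(o_1)+o_1^p$ if $j=1$, and
$\tau(o_j)$ if $j\ge2$. The Picard scheme of $X'$ is smooth, so this
obstruction vanishes. Hence $o_1\in\Lambda$, and $o_j=0$ for
$j\ge2$. The claims follow by induction on $j$.
\end{proof}

\subsection{Specialization to infinity.}
Put $\chi=\chi(\OO_X)$. As $K_X=0$, the Riemann--Roch formula reads
$\chi(G)=\operatorname{rk}(G)\chi+\ch_2(G)$, with $2\ch_2(G)\in\Z$.
For a sheaf $G$ on $X'$ we have $\ch_2(\Fr^*G)=p^2\ch_2(G)$.

\begin{lemma}\label{rr}
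Let $L$ be a line bundle on $X$ such that $E_0\otimes L$ has a lift to
an $\wh\A_0$-module. Then $L^2\equiv-\chi\bmod p$.
\end{lemma}

\begin{proof}
The fibers of $\A_0$ at $0$ and $\infty$ have the same Euler
characteristic. The first is $\End(E_0)$, where $E_0$ has rank $p$ and
trivial determinant. By \eqref{infty} the second is $\Fr^*B^\vee$,
where $B=\Fr_*\OO_X$ has rank $p^2$ and $\ch_2(B)=(1-p^2)\chi$. Thus
$2p\ch_2(E_0)=p^2(1-p^2)\chi$, and
\begin{equation}\label{chi}
\chi(E_0\otimes L)=p\chi+\tfrac p2\bigl(L^2+(1-p^2)\chi\bigr).
\end{equation}

By Grothendieck's existence theorem, the lift is algebraic over
$k[[h]]$. Its generic fiber is a $\D$-module on $X'\otimes k((h))$,
locally free of rank $p^3$, with Euler characteristic \eqref{chi}.
Spread it out over a finitely generated $k(t)$-subalgebra of $k((h))$
and specialize to a closed point. We get a module with the same
invariants over a finite extension of $k(t)$.

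Choose a discrete valuation ring of this extension lying over $t=0$,
and extend the module to a coherent $\D$-module flat over that ring.
By \eqref{infty}, its special fiber is $\Fr^*G$ for a coherent sheaf
$G$ of rank $p$ on $X'$. So \eqref{chi} equals $p\chi+p^2\ch_2(G)$,
that is, $L^2+(1-p^2)\chi=2p\ch_2(G)\in p\Z$.
\end{proof}

\subsection{Surfaces.}\label{surf.pf}

\begin{proof}[Proof of Theorem~\ref{surf}]
If $X$ is not proper, then $H^2(X,\OO_X)=0$. So $E_\gamma$ has a lift
for every $\gamma$, which proves (i).

Let $X$ be K3 or abelian. The quotient of the de Rham complex by
$\OO'$ is quasi-isomorphic to $\Omega^1_X/d\OO_X\to\Omega^2_X$. So a
restricted structure exists if and only if $[\Omega]\in H^2_{DR}(X)$
comes from $H^2(X,\OO')$. This means that the smallest terms of the
Hodge and the conjugate filtrations agree. The middle terms are their
orthogonal complements, so the condition says that $X$ is
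superspecial. Assume from now on that this holds.

Let $V\subset H^1(X,\Omega^1_X)$ be the image of $\NS(X)$. The
intersection form on $\NS(X)/p$ has rank
$m=b_2-2=\dim H^1(X,\Omega_X^1)$, where $m=20$ or $m=4$. Therefore $V$
spans $H^1(X,\Omega_X^1)$, and
\begin{equation}\label{V}
V\cong\NS(X)/p\NS(X)^\vee
\end{equation}
is an $\F_p$-form of this space with a non-degenerate quadratic form.
On a smooth proper curve, every class in $H^1(\Hl)$ comes from a line
bundle, because the Brauer group vanishes. Since smooth curves
generate $\NS(X)$, every $\bar\gamma$ pairs with $V$ into $\F_p$. Thus
$V$ is exactly the set of all $\bar\gamma$.

By Lemma~\ref{quad} and \eqref{zero}, the class $o(\A)$ of a matrix
quantization depends only on $v=\overline{\rho(\A)}\in V$. Identify
$H^2(X,\OO_X)$ with $k$ by means of $\pm\Omega$, with the sign chosen
so that
$$
o(v)=\tfrac12v^2+\ell(v)+o(0),
$$
where $\ell:V\to k$ is additive. By Proposition~\ref{higher}, all
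values of $o$ lie in the $\F_p$-line $\Lambda$. This line contains
$o(v+w)-o(v)-o(w)+o(0)=v\cdot w$, so $\Lambda=\F_p$. Thus $o$ is a
polynomial over $\F_p$ with non-degenerate quadratic part. By the
standard count of points on quadrics, it has at least
$$
p^{m-1}-(p-1)p^{m/2-1}>2p^{m-2}
$$
zeros.

Let $o(v)=0$. The global quantization $(\A_0,E_0\otimes L)$ has class
$\pm[L]$, so we can choose $L$ for which this class maps to $v$. By
Proposition~\ref{higher} and Lemma~\ref{rr}, we get $v^2=-\chi$. Hence
the affine function $o(v)-\frac12(v^2+\chi)$ vanishes at all zeros of
$o$. These do not lie in an affine hyperplane, because on a hyperplane
$o$ is a non-zero polynomial of degree $2$ and has at most $2p^{m-2}$
zeros. We conclude that
\begin{equation}\label{value}
o(v)=\tfrac12(v^2+\chi).
\end{equation}
If $\gamma=\rho(\OO_h)$, then $o(\bar\gamma)=0$. Conversely, if
$o(\bar\gamma)=0$, then $E_\gamma$ has a lift $M$ by
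Proposition~\ref{higher}, and $\End(M)^{op}$ is a Frobenius-constant
quantization of class $\gamma$. This proves (ii).

Let $X$ be K3 and let $\rho(\OO_h)=\gamma$. Since
$H^0(X,\Hl)\subset H^0(X,\Omega_X^1)=0$, the torsor of
Lemma~\ref{tors} for $\OO_h$ and $\wh\A_\gamma$ has a unique section.
The equivalences belonging to it form a gerbe bound by $\U$. Let
$\beta(\OO_h)\in H^2(X,\U)$ be its class. The formal Brauer group of a
supersingular K3 surface is additive \cite{A3}, so
$H^2(X,\U)\cong hk[[h]]$ is killed by $p$.

By Proposition~\ref{higher}, every class in this group is therefore
represented by a cocycle of the form $m_{ab}m_{bc}m_{ac}^{-1}$. As
this cocycle is central, the algebras $\End(M_a)^{op}$ glue to a
Frobenius-constant quantization with that class. So $\beta$ is
surjective. If two quantizations have the same $\gamma$ and $\beta$,
there is a global equivalence $(M,\iota)$ between them. Since
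$H^1(X,\OO_X)=0$, the section $\iota^{-1}(1)$ lifts to a global
generator of $M$, which gives an isomorphism. This proves (iii).
\end{proof}

\section{Manifolds with no quantization.}

Let $p\ge5$, and let $\Sigma$ be the superspecial K3 surface with a
fixed symplectic form. Its restricted structure is unique. We
construct fibrations with fiber $\Sigma$ whose monodromy fixes no
solution of $v^2=-2$ in the space $V$ of \eqref{V}.

\subsection{A finite group.}
The existence of the action below is known \cite{OS}. We give a
construction because we need its invariant lattice.

\begin{lemma}\label{group}
There is a group $\Gamma$ of order $288$ which acts faithfully and
symplectically on $\Sigma$ and fixes no $v\in V$ with $v^2=-2$.
\end{lemma}

\begin{proof}
Mukai's group $\Gamma=\mathfrak A_{4,4}$, of order $288$, acts
symplectically on a complex K3 surface. Its invariant lattice $I$ in
$H^2$ is positive definite, of rank $3$ and determinant $288$. The
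complement $K$ is negative definite of rank $19$ and has no vectors of
square $-2$, and $\Gamma$ acts trivially on its discriminant form
$q_K=-q_I$. See \cite[\S10.3, no.~78]{Ha} and \cite[\S4]{BH}.

The lattice $N=\NS(\Sigma)$ has signature $(1,21)$, and $q_N$ is the
anisotropic form on $(\Z/p)^2$ \cite{O1}. We claim that there is an
even lattice $J$ of signature $(1,2)$ with discriminant form
$q=q_I\oplus q_N$. By \cite[Theorem 1.10.1]{Ni}, an even lattice with
signature $(s_+,s_-)$ and a given discriminant form $q$ of order $|q|$
exists if and only if three conditions hold. The signature of $q$ must
be $s_+-s_-$ modulo $8$; in our case $3-20\equiv1-2$. The length of
$q$ must be at most the rank, as it is here. Finally, at each prime
$l$ where the length equals the rank, there is a condition which
involves only the $l$-part of $q$ and the class of $(-1)^{s_-}|q|$
modulo squares of $l$-adic units. In our case such a prime is $2$ or
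$3$, and $(-1)^{s_-}|q|=288p^2$. So the condition is the same as the
one satisfied by $I$, and the claim follows.

Glue $K$ and $J$ along $q_I$. The result is an even lattice of
signature $(1,21)$ with discriminant form $q_N$, hence isomorphic to
$N$ \cite[Corollary 1.13.3]{Ni}. The group $\Gamma$ acts on it,
trivially on $J$ and on the discriminant group. The coinvariant
lattice is $K$, which is negative definite and has no vectors of
square $-2$. For $p\ge5$, the crystalline Torelli theorem \cite{O2}
realizes any finite group of isometries with these properties by
symplectic automorphisms of $\Sigma$; see \cite[\S3]{OS}.

Since $p\nmid288$, we have $N\otimes\Z_p=(K\oplus J)\otimes\Z_p$ and
$(K/p)^\Gamma=0$. Write $J\otimes\Z_p=\langle u\rangle\oplus J_1(p)$,
where $u$ is a unit and $J_1$ is a unimodular binary form. Then
$V^\Gamma$ is a line with the form $\langle u\rangle$. The form $J_1$
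is anisotropic modulo $p$, so $-\det J_1$ is not a square. Modulo
squares we have $u\det J_1=288=2$, and hence $-2u=-\det J_1$. So the
equation $ua^2=-2$ has no solution in $\F_p$.
\end{proof}

\subsection{The examples.}\label{none.pf}

\begin{proof}[Proof of Theorem~\ref{none}]
Let $Y$ be a quasi-projective symplectic manifold with a free
symplectic action of $\Gamma$. Assume that $Y$ admits restricted
structures, and that each of them has a Frobenius-constant
quantization. Averaging over $\Gamma$ gives an invariant restricted
structure. So the symplectic manifold
$$
X=(\Sigma\times Y)/\Gamma
$$
admits restricted structures.

Suppose that one of them has a Frobenius-constant quantization, and
let $\mathcal B$ be its pullback to the \'etale cover
$Z=\Sigma\times Y$. Since $H^0(Z',\Omega^1)=H^0(Y',\Omega^1)$, the
restricted structure on $Z$ is a product. By Theorem~\ref{surf} and
the assumption on $Y$, it also has a product quantization
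$\mathcal C=\OO_h^\Sigma\boxtimes\OO_h^Y$. Put
$\gamma_0=\rho(\OO_h^\Sigma)$ and $\delta=\delta(\mathcal B,\mathcal
C)$. For $y\in Y(k)$, let $\delta_y\in H^1(\Sigma,\Hl)$ be the
restriction of $\delta$ to $\Sigma\times\{y\}$. The map
$y\mapsto\bar\delta_y$ is a morphism from $Y$ to
$H^1(\Sigma,\Omega^1)$ with values in the finite set $V$. So
$$
v=\bar\gamma_0+\bar\delta_y\in V
$$
does not depend on $y$.

For $g\in\Gamma$ we have $g^*\mathcal B\cong\mathcal B$, and therefore
$g^*\delta-\delta=\delta(\mathcal C,g^*\mathcal C)$. The restriction
of this class to $\Sigma\times\{y\}$ is
$\delta(\OO_h^\Sigma,g^*\OO_h^\Sigma)=\gamma_0-g^*\gamma_0$. Hence $v$
is $\Gamma$-invariant.

Now apply Lemma~\ref{quad} to $\mathcal C$ and $\mathcal B$, which
both have $o=0$, and restrict the resulting congruence to
$\Sigma\times\{y\}$. The image of $H^2(Z,\OO')$ restricts to zero by
\eqref{zero}. The components of $\theta$ and $\bar\delta$ in the
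direction of $Y$ restrict to zero because $H^1(\Sigma,\OO_\Sigma)=0$.
We obtain
$$
\langle\theta(\OO_h^\Sigma),\bar\delta_y\rangle
-\tfrac12\Theta(\bar\delta_y,\bar\delta_y)=0.
$$
By Lemma~\ref{quad} applied on $\Sigma$, the left-hand side is
$o(v)$. So $v^2=-2$ by \eqref{value}, which contradicts
Lemma~\ref{group}.

It remains to find $Y$. Take a $\Gamma$-stable affine open subset of
$\Sigma$ on which $\Gamma$ acts freely, and multiply it by
$\mathbb A^{2n-4}$. This $Y$ satisfies our assumptions by (L2), and
$\dim X=2n$.

For a projective example, let $T$ be a superspecial abelian surface.
Let each subgroup $C\subset\Gamma$ of prime order (that is, of order
$2$ or $3$) act freely on $T$ by translations, and put
$$
Y=\prod_C\operatorname{Map}_C(\Gamma,T),
$$
where $\operatorname{Map}_C$ denotes the $C$-equivariant maps. This is
a power of $T$, on which $\Gamma$ acts by permutations of the factors
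and translations, hence symplectically. Evaluation at $1\in\Gamma$
gives a $C$-equivariant map $Y\to T$. So every $C$ acts freely on $Y$,
and therefore so does $\Gamma$. By the K\"unneth formula for
$H^0(Y',\Omega^1)$, every restricted structure on $Y$ is a product of
restricted structures on the factors. Each of these has a
Frobenius-constant quantization by Theorem~\ref{surf}.
\end{proof}

\end{document}
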